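\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\rn{{\mathbb R^n}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cN{{\mathcal N}}
\def\cY{{\mathcal Y}}
\def\lz{\lambda}
\def\dz{\delta}
\def\ez{\varepsilon}
\def\vz{\varphi}
\def\la{\langle}
\def\ra{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{The critical exponent for the Riesz transform characterization
of Hardy and Orlicz-Hardy spaces in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
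\maketitle

\begin{abstract}
Let $R$ be the vector of first order Riesz transforms on $\rn$, and let
$p_n$ be the least number such that, for all $p\in(p_n,1]$, the $H^p$
quasi-norm of $f\in L^2(\rn)$ is equivalent to $\|f\|_{L^p}+\|Rf\|_{L^p}$.
The subharmonicity theorem of Stein and Weiss gives $p_n\le1-1/n$, while
counterexamples going back to Wolff and to Aleksandrov and Kargaev give
$p_n\ge1-2/(n+1)$. We prove that the counterexamples are asymptotically
sharp: $p_n=1-2/n+o(1/n)$. More generally, if $K<2$ and $n$ is large, then
$R$ characterizes every Orlicz-Hardy space $H_\Phi(\rn)$ with $\Phi$ of
upper type $1$ and lower type $1-K/n$. The proof replaces subharmonicity by
an iterated obstacle problem for $\sqrt{-\Delta}$ and a construction of
sign-changing test functions, controlled along Brownian paths.
\end{abstract}

\noindent{\small\emph{Mathematics Subject Classification}: 42B30, 42B20,
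42B35, 31B05.\\
\emph{Keywords}: Orlicz-Hardy space, Riesz transform, conjugate harmonic
functions, obstacle problem, hypercontractivity.}

\section{Introduction}

Stein and Weiss \cite{SW} defined Hardy spaces in several variables through
systems of conjugate harmonic functions or, in terms of boundary values,
through the Riesz transforms $R:=\nabla(-\Delta)^{-1/2}$. Since the work of
Fefferman and Stein \cite{FS}, these spaces have also been described by
maximal functions, area functions and atoms. The later descriptions are valid
on $\rn$ for every $p\in(0,1]$. They have been carried over to Orlicz-Hardy
spaces \cite{Ja,Vi}, to Lipschitz domains \cite{CKS,AR} and, by Yang and Yang
\cite{YY}, to both at once. For the original description, however, the range
of validity is not known even on $\rn$. The question is for which $p$ one has
\begin{equation}\label{1.1}
\|f\|_{H^p(\rn)}\le C\left(\|f\|_{L^p(\rn)}+\|Rf\|_{L^p(\rn)}\right)
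\quad\text{for all } f\in L^2(\rn).
\end{equation}

If $U$ is harmonic in $n+1$ variables, then $|\nabla U|^{(n-1)/n}$ is
subharmonic, and this gives \eqref{1.1} for $p>(n-1)/n$; see \cite{SW,FS}.
The same restriction appears in the extensions to Musielak-Orlicz-Hardy spaces
by Cao, Chang, Yang and Yang \cite{CCYY} and to ball quasi-Banach function
spaces by Wang, Yang and Yuan \cite{WYY}, where it is described as best
possible. Smaller exponents are reached by adding Riesz transforms of higher
order \cite{CZ,FS}. Uchiyama \cite{Uc} avoided subharmonicity by constructing
test functions, for $p$ sufficiently close to $1$.

On the other hand, Wolff \cite{Wo} discovered that the theory of harmonic
gradients in $\mathbb R^3_+$ breaks down for small $p$. His method was
developed by Bourgain and Wolff \cite{BW} and by Aleksandrov and Kargaev
\cite{AK}. With the Poisson kernel as building block, it disproves
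\eqref{1.1} for $p<(n-1)/(n+1)$. The two bounds for $1-p$ thus differ by a
factor which tends to $2$. We show that, in high dimensions, the truth lies
at the side of the counterexamples.

To state the result, we fix some notions. An \emph{Orlicz function} is a
nondecreasing function $\Phi$ on $[0,\infty)$ which vanishes only at $0$ and
tends to infinity. It is of \emph{upper} (resp. \emph{lower}) \emph{type} $p$
if $\Phi(st)\le Ct^p\Phi(s)$ for all $s>0$ and all $t\ge1$ (resp. $t\le1$).
We write $\|f\|_{L^\Phi}:=\inf\{\lz>0:\int\Phi(|f|/\lz)\le1\}$.

\begin{definition}
Let $\Phi$ be an Orlicz function of upper type $1$ and of some positive lower
type. The \emph{Orlicz-Hardy space} $H_\Phi(\rn)$ consists of the tempered
distributions $f$ whose grand maximal function lies in $L^\Phi(\rn)$, and
$\|f\|_{H_\Phi(\rn)}$ is the $L^\Phi$ quasi-norm of that function.
\end{definition}

\begin{definition}
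The \emph{critical exponent} $p_n$ is the infimum of all $p_0\in(0,1)$ such
that \eqref{1.1} holds, with some $C=C(n,p)$, for every $p\in(p_0,1]$.
\end{definition}

\begin{theorem}\label{t1}
{\rm(i)} For every $K\in(1,2)$ there exists $n_0(K)$ with the following
property. Let $n\ge n_0(K)$ and let $\Phi$ be an Orlicz function of upper type
$1$ and lower type $1-K/n$. Then $f\in L^2(\rn)$ belongs to $H_\Phi(\rn)$ if
and only if $f$ and $|Rf|$ belong to $L^\Phi(\rn)$, and
$$\|f\|_{H_\Phi(\rn)}\sim\|f\|_{L^\Phi(\rn)}+\|Rf\|_{L^\Phi(\rn)}$$
with constants independent of $f$.

{\rm(ii)} If $n\ge2$ and $0<p<(n-1)/(n+1)$, then \eqref{1.1} fails.

Consequently,
$$p_n=1-\frac2n+o\Big(\frac1n\Big)\quad\text{as } n\to\infty.$$
\end{theorem}

The new assertion is (i). Part (ii) follows the constructions of
\cite{Wo,BW,AK} and is not claimed as new; we include a short proof in order
to have exactly the statement needed. In the language of Stein and Weiss, (i)
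has the following consequence.

\begin{corollary}\label{c1}
Let $K\in(1,2)$, $n\ge n_0(K)$ and $1-K/n\le p\le1$. Let $F$ be the gradient
of a harmonic function on $\mathbb R^{n+1}_+$ with
$\sup_{t>0}\|F(\cdot,t)\|_{L^p}<\infty$. Then its nontangential maximal
function $F^*$ lies in $L^p(\rn)$, its nontangential limit $F(\cdot,0)$ exists
almost everywhere, and $\|F^*\|_{L^p}\le C\|F(\cdot,0)\|_{L^p}$.
\end{corollary}

\begin{remark}
(i) We do not compute $n_0(K)$, and the exact value of $p_n$ for a given
$n\ge2$ remains open.

(ii) Let $\Omega$ be a half-space and $\Delta_D$ its Dirichlet Laplacian. By
odd reflection, Theorem \ref{t1}(i) shows that, for the same $n$ and $\Phi$,
the heat maximal quasi-norm $\|f\|_{H_{\Phi,\,\cN_h}(\Omega)}$ of \cite{YY} is
equivalent on $L^2(\Omega)$ to
$\|f\|_{L^\Phi(\Omega)}+\|\nabla(-\Delta_D)^{-1/2}f\|_{L^\Phi(\Omega)}$.
\end{remark}

Let us describe the strategy. We work on a torus and put
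$\Lambda:=\sqrt{-\Delta}$ and $\cD:=\int\Phi(|f|+|Rf|)$. We truncate $f$
successively at all heights $2^k$, alternately from above and from below, by
solving an obstacle problem for $\Lambda$. The use of this problem as a
dimension-free substitute for the Calder\'on-Zygmund decomposition is due to
Ouyang, Spector and Stockdale \cite{OSS}. Let $\cY$ be the weighted size of the
pieces removed, and $\cN$ a weighted sum of the $L^1$ norms of the truncations.
For a radial maximal function $M_\zeta f$ and any small $\eta>0$, we prove
\begin{equation}\label{1.2}
\int\Phi(M_\zeta f)\ls_n\cD+\cY,\qquad \cY\ls\cD+\cN,\qquad
\cN\ls\cD+(\eta+o(1))\cY .
\end{equation}
The constants in the last two inequalities do not depend on $n$, so that $\cY$
can be absorbed when $n$ is large.

The second inequality is Proposition \ref{p1}. The other two rest on
Propositions \ref{p2} and \ref{p3} where, in the spirit of \cite{Uc}, we
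construct test functions $\vz$ dominated by a weight $w$ which is small where
$f$ is large. This is where the number $2$ appears. Along a Brownian path, $w$
grows at most like $\tau^\kappa$, where $\kappa$ can be taken less than $1$
when $K<2$. The relevant average $Z$ of $\vz$ has drift $(Z-\vz)/(2\tau)$.
Choosing $\vz=-w$ when $Z$ reaches $w$ produces the drift $w/\tau$, which
exceeds $\kappa w/\tau$ exactly when $\kappa<1$.

Section \ref{s2} contains preliminaries on Orlicz functions, the heat semigroup
and the weights. Section \ref{s3} is devoted to the proof of Theorem \ref{t1}.

We end with our conventions. Functions are real-valued. Except in Proposition
\ref{p5}, $K\in(1,2)$ is fixed, $p:=1-K/n$, and $n$ is large. The constant
implied by $\ls$ \emph{depends at most on $K$}; that implied by $\ls_n$ may
also depend on $n$. The symbol $o(1)$ denotes a quantity which tends to $0$ as
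$n\to\infty$, uniformly in everything except $K$ and the parameter $\eta$.
Finally, $\chi_E$ is the characteristic function of $E$, and
$t_\pm:=\max\{\pm t,0\}$.

\section{Preliminaries}\label{s2}

\subsection{Orlicz functions}

Let $\Phi$ be as in Theorem \ref{t1}(i). It is equivalent to
$t\mapsto\sup_{s>0}\Phi(s)\min\{t/s,(t/s)^p\}$. Hence we assume from now on
that \emph{$\Phi(t)/t$ is nonincreasing and $\Phi(t)/t^p$ is nondecreasing}.
Then $\Phi$ is continuous and subadditive, and the numbers
$\omega_k:=2^{-k}\Phi(2^k)$ satisfy
\begin{equation}\label{2.1}
\omega_{k+1}\le\omega_k\le2^{K/n}\omega_{k+1},\qquad k\in\Z.
\end{equation}
Fix a nonnegative $\zeta\in C_c^\infty(B(0,1))$ with integral $1$, and let
$\zeta_r:=r^{-n}\zeta(\cdot/r)$ and $M_\zeta f:=\sup_{r>0}|\zeta_r*f|$. We use
two known facts \cite[Section 2]{CCYY}: $\|f\|_{H_\Phi(\rn)}$ is equivalent to
$\|M_\zeta f\|_{L^\Phi(\rn)}$, and the Riesz transforms are bounded on
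$H_\Phi(\rn)$.

\subsection{The heat semigroup}

Let $\T:=\rn/(L\Z)^n$, with Lebesgue measure. No constant below depends on $L$.
Functions on $\T$ are regarded as periodic functions on $\rn$. Unless
otherwise indicated, integrals, the norms $\|\cdot\|_q$ and the pairing
$\la\cdot,\cdot\ra$ refer to $\T$. Let $S_t:=e^{t\Delta}$ and
$Mg:=\sup_{t>0}S_t|g|$. For $q>1$, the norm of $M$ on $L^q(\T)$ is bounded in
terms of $q$ alone \cite{St70}. If $\int g=0$, then, by \cite{St83} and
transference,
\begin{equation}\label{2.2}
\|Rg\|_2=\|g\|_2,\qquad\|Rg\|_4\ls\|g\|_4 .
\end{equation}
For $d\in W^{1,2}(\T)$ we have
\begin{equation}\label{2.3}
\Lambda d=\frac1{2\sqrt\pi}\lim_{\ez\to0}\int_\ez^\infty(d-S_td)\,
\frac{dt}{t^{3/2}}\ \text{ in }L^2,\qquad
\|d-S_td\|_\infty\ls\sqrt t\,\|\Lambda d\|_\infty .
\end{equation}
The second formula follows from
$\Lambda^{-1}=\pi^{-1/2}\int_0^\infty S_s\,s^{-1/2}ds$. By the first, if
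$d\ge0$, then $\Lambda d\le0$ almost everywhere on $\{d=0\}$.

Let $B_t$ be Brownian motion in $\rn$ with generator $\Delta$ and $B_0=0$. For
a random variable $X$ and $q\ne0$, put $\|X\|_{(q)}:=(\E|X|^q)^{1/q}$. Let
$0<t<t'$, let $X$ be a function of $B_{t'}$, and let $\bar X:=\E[X|B_t]$. The
inequalities of Nelson \cite{Ne} and Borell \cite{Bo} give
\begin{align}
\|\bar X\|_{(3)}&\le\|X\|_{(2)}&&\text{if } t'=2t,\label{2.4}\\
\|\bar X\|_{(-a)}&\ge\|X\|_{(a)}&&\text{if } X>0,\ 0<a<1,\
t/t'=(1-a)/(1+a).\label{2.5}
\end{align}
We also use the Gaussian spectral gap, in the two forms
\begin{equation}\label{2.6}
\operatorname{Var}\bar X\le\frac t{t'}\operatorname{Var}X,\qquad
\operatorname{Var}d(x+B_t)\le2t\,S_t(|\nabla d|^2)(x).
\end{equation}

\subsection{Admissible weights}

Put $K':=(K+2)/2$ and $\kappa:=(K'/2)^{1/2}\in(1/2,1)$. Let $C_0\ge1$ be a
bound, depending only on $K$, for the norm of $M$ on $L^{1/\sqrt\kappa}(\T)$.

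\begin{definition}
An \emph{admissible weight} is a function $w=W^{-2\kappa/n}$, where
$W:\T\to[1,\infty)$ is a bounded Borel function such that $S_tW\le3C_0W$
everywhere, for all $t>0$. We write $w_t:=S_tw$ and $w_0:=w$.
\end{definition}

In high dimensions such a weight is almost deterministic along Brownian paths.

\begin{lemma}\label{l1}
Let $w$ be admissible, $x\in\T$, $t>0$ and $\sigma\ge0$. Then

{\rm(i)} $w_\sigma\le(1+o(1))\max\{1,\sigma/t\}^\kappa\,w_t$;

{\rm(ii)} $\|w_\sigma(x+B_t)-w_{\sigma+t}(x)\|_{(6)}\ls n^{-1/2}w_{\sigma+t}(x)$;

{\rm(iii)} $\|w_\sigma(x+B_t)-w_\sigma(x)\|_{(2)}\ls
(\frac t{\sigma+t})^{1/2}\,w_{\sigma+t}(x)$.
\end{lemma}

\begin{proof}
By Jensen's inequality, $w_t\ge(S_tW)^{-2\kappa/n}\ge(3C_0)^{-2\kappa/n}w$.
With the semigroup property, this gives (i) for $\sigma\le t$.

Let $a:=n^{-1/2}$, $X_t:=W(x+B_t)$ and $\xi_t:=|B_t|^2/(4t)-n/2$. Then
$\E e^{c\xi_t}=e^{-cn/2}(1-c)^{-n/2}\ls1$ for $|c|\le a$, and the density $G_t$
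of $B_t$ satisfies $G_t(B_t)=(4\pi et)^{-n/2}e^{-\xi_t}$. For $t<t'$, Bayes'
formula gives
$$3C_0X_{t'}\ge S_{t'-t}W(x+B_{t'})
=G_{t'}(B_{t'})\,\E\Big[\frac{X_t}{G_t(B_t)}\Big|B_{t'}\Big]
=\Big(\frac t{t'}\Big)^{n/2}e^{-\xi_{t'}}\E[X_te^{\xi_t}|B_{t'}].$$
Raise this to the power $-a/4$ and use the inequalities of Cauchy-Schwarz and
Jensen. We get $\|X_{t'}\|_{(-a/4)}\ge e^{-C\sqrt n}(t/t')^{n/2}\|X_t\|_{(-a)}$.
Given $u\le t'$, take $t=u(1-a)/(1+a)$. Since $3C_0X_t\ge\E[X_u|B_t]$,
\eqref{2.5} yields
\begin{equation}\label{2.7}
\|X_{t'}\|_{(-a/4)}\ge e^{-C\sqrt n}(u/t')^{n/2}m_u,\qquad
m_u:=\|X_u\|_{(a)} .
\end{equation}
With $u=t'$, this shows that $\E\exp(\frac a4|\log(X_u/m_u)|)\ls1$. Therefore
$$\big\|m_u^{2\kappa/n}\,w(x+B_u)-1\big\|_{(6)}\ls n^{-1/2}.$$
This is (ii) for $\sigma=0$, and the general case follows by conditioning. It
also shows that $w_u(x)=(1+o(1))m_u^{-2\kappa/n}$. As
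$m_{t'}\ge\|X_{t'}\|_{(-a/4)}$, \eqref{2.7} now gives the rest of (i).

Finally, $u\partial_uw_u(x)=\E[(w(x+B_u)-w_u(x))\xi_u]$ and
$\|\xi_u\|_{(2)}=\sqrt{n/2}$, so that $|u\partial_uw_u|\ls w_u$ by (ii). This
and (i) bound the mean of the random variable in (iii), and \eqref{2.6} bounds
its variance.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s3}

We begin with the decomposition of $f$ and the second inequality in
\eqref{1.2}.

\begin{proposition}\label{p1}
Let $f\in C^\infty(\T)$, $\int f=0$ and $\cD:=\int\Phi(|f|+|Rf|)$. For
$k\in\Z$ there exist functions $g_k$, nonnegative continuous functions
$d_k\in W^{1,2}(\T)$ and numbers $Y_k$ such that $g_k=f$ and $d_k=0$ for large
$k$ and, with $\Omega_k:=\{d_k>0\}$,
\begin{equation}\label{3.1}
|g_k|\le2^{k+2},\quad a_k:=g_{k+1}-g_k=(-1)^k\Lambda d_k,\quad
\|a_k\|_1+2^k|\Omega_k|\ls Y_k .
\end{equation}
Moreover, $\cY:=\sum_k\omega_kY_k$ is finite, and
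$$\cY\ls\cD+\cN,\quad\text{where }\
\cN:=\sum_k(\omega_{k-1}-\omega_k)\|g_k\|_1 .$$
\end{proposition}

The proof uses the next lemma. Its first half is a periodic, signed form of the
decomposition in \cite{OSS}. Inequality \eqref{3.2} comes from the translation
invariance of the obstacle problem.

\begin{lemma}\label{l2}
Let $g\in L^\infty(\T)$ and $\int g=0$. For each $\lz>0$ there is a unique
continuous $d^\lz\in W^{1,2}(\T)$ such that $d^\lz\ge0$ and
$\mu^\lz:=g-\Lambda d^\lz\le\lz$, with equality on $\Omega^\lz:=\{d^\lz>0\}$.
Off $\Omega^\lz$ we have $\mu^\lz\ge g$ and $R\mu^\lz=Rg$ almost everywhere.
For every $\nu>0$ there is $\lz\in[\nu,2\nu]$ such that
\begin{equation}\label{3.2}
\int_{\Omega^\lz}|R\mu^\lz|\le\int|Rg|\,\rho,\qquad
\rho:=\big[\nu^{-1}(\mu^\nu-g)_++\chi_{\Omega^\nu}\big]\chi_{\{g\le2\nu\}}.
\end{equation}
\end{lemma}

\begin{proof}
Two solutions $d,d'$ satisfy $\la\Lambda(d-d'),d-d'\ra\le0$, so they differ by a
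constant. Each vanishes somewhere, because $\int\mu^\lz=0$. This proves
uniqueness. The assertions off $\Omega^\lz$ hold because $\Lambda d^\lz\le0$
and $\nabla d^\lz=0$ almost everywhere there.

For $\ez>0$, consider the penalized equation
$$\Lambda d+\mu=S_\ez g,\qquad\mu=\lz-e^{-d/\ez}.$$
For large $C$, the functions $\Lambda^{-1}S_\ez g\pm C$ are a supersolution and
a subsolution. Hence there is a bounded solution, which is unique and smooth.
Let $q:=\ez^{-1}e^{-d/\ez}$. The operator $\Lambda+q$ has a symmetric,
positivity preserving inverse, and so $d$ depends smoothly on $\lz$.
Differentiation in $x$ and in $\lz$ gives
$$(\Lambda+q)R\mu=q\,RS_\ez g,\quad\partial_\lz d=-(\Lambda+q)^{-1}1,\quad
\partial_\lz\mu=1-q(\Lambda+q)^{-1}1 .$$
It follows that
\begin{equation}\label{3.3}
\int|R\mu|\le\int(\Lambda+q)^{-1}(q|RS_\ez g|)
=\int|RS_\ez g|\,(1-\partial_\lz\mu).
\end{equation}
At a minimum point of $d$, the function $\mu$ is minimal and $\Lambda d\le0$.
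Thus $-\|g\|_\infty\le\min\mu\le0$. Consequently $\Lambda d$ stays bounded and
$\min d\to0$ as $\ez\to0$. By compactness and uniqueness, $d$ converges
uniformly to a solution $d^\lz$, and $\mu\to\mu^\lz$ weakly$^*$ in $L^\infty$.
The sets $\Omega^\lz$ decrease as $\lz$ increases, since $\partial_\lz d\le0$.

Integrate \eqref{3.3} over $\lz\in[\nu,2\nu]$ and let $\ez\to0$, using weak
lower semicontinuity on the left. After subtracting the integrals over
$\T\setminus\Omega^\lz$, we obtain
$$\int_\nu^{2\nu}\!\!\int_{\Omega^\lz}|R\mu^\lz|\,dx\,d\lz\le
\int|Rg|\Big(\mu^\nu-\mu^{2\nu}+\int_\nu^{2\nu}\chi_{\Omega^\lz}\,d\lz\Big).$$
The bracket vanishes on $\Omega^{2\nu}$. Elsewhere $g\le\mu^{2\nu}\le2\nu$, and
the bracket is at most $\nu\rho$. This proves \eqref{3.2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Let $\eta_0\in(0,1)$ be an absolute constant, chosen at the end; implied
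constants do not depend on it. Put $g_k:=f$ and $d_k:=0$ when
$2^k\ge\|f\|_\infty$, and proceed downwards. For all $k$, let
$Y_k:=2^{-k}\|g_{k+1}\|_2^2$. Given $g_{k+1}$, apply Lemma \ref{l2} with
$g:=(-1)^kg_{k+1}$ and $\nu:=2^k$, and put
$$V_k:=\|g\|_1-\|\mu^\nu\|_1=2\int(g_--\mu^\nu_-).$$
The last integrand is nonnegative, since $\mu^\lz\ge\min\{g,\lz\}$. If
$V_k\ge\eta_0Y_k$, take $\lz:=\nu$. Otherwise take $\lz$ as in \eqref{3.2}. Set
$g_k:=(-1)^k\mu^\lz$ and $d_k:=d^\lz$.

Since the signs alternate, $|g_k|\le2^{k+2}$. For every $\lz\in[\nu,2\nu]$, the
function $\mu^\lz-\min\{g,\lz\}$ lies between $0$ and $C2^k$, and its integral
is $\int(g-\lz)_+\le Y_k$. Hence $\|\mu^\lz-g\|_1\ls Y_k$ and
$\lz^2|\Omega^\lz|\le\|\mu^\lz\|_2^2\ls2^kY_k$. This gives \eqref{3.1}, and
also $\rho\ls1$ and $\|\rho\|_2^2\ls2^{-k}Y_k$. The sum $\cY$ converges because
$Y_k\ls2^k|\T|$ for all $k$, and $Y_k=2^{-k}\|f\|_2^2$ for large $k$.

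Let $A_k:=\|g_{k+1}\|_1-\|g_k\|_1\ge0$ and $\cA:=\sum_k\omega_kA_k$. Since
$\omega_k\|f\|_1\le\cD$ for large $k$, summation by parts gives
$\cA\le\cD+\cN$. It therefore suffices to prove that
\begin{equation}\label{3.4}
\cY\ls\mathcal E:=\eta_0\cY+\eta_0^{-1}(\cD+\cA),
\end{equation}
and then to take $\eta_0$ small. We may assume that $\mathcal E\le\cY$. Call a
nonnegative sequence $(x_k)$ \emph{small} if
$\sum_k\omega_kx_k\ls\cY^{1-c}\mathcal E^c$ for some absolute $c\in(0,1]$.
Smallness is preserved by finite sums, by bounded shifts of the index and, by
H\"older's inequality, by passing to $Y_k^{1-c}x_k^c$. The sequences
$$\eta_0Y_k,\qquad A_k/\eta_0,\qquad D_k:=2^{-k}\int\min\{|Rf|,2^k\}^2$$
are small, the last one by \eqref{2.1}. To get \eqref{3.4}, we show that $Y_k$
is small.

Write $T_k:=Rg_k$. By \eqref{2.2}, $\|T_{k+1}\|_2^2=2^kY_k$ and
$\|T_{k+1}\|_4^4\ls2^{3k}Y_k$. So, for every measurable set $E$,
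\begin{equation}\label{3.5}
2^{-k}\int_E|T_{k+1}|^2\ls\min\Big\{(2^k|E|\,Y_k)^{1/2},\
Y_k^{1/3}\Big(\int_E|T_{k+1}|\Big)^{2/3}\Big\}.
\end{equation}

Let $N_k:=\Omega_{k+2}\cap\{(-1)^kg_{k+1}\le2^{k+1}\}$. On $\Omega_{k+2}$ we have
$(-1)^kg_{k+2}\ge2^{k+2}$. The positive part of $(-1)^kg_{k+1}$ is everywhere at
most that of $(-1)^kg_{k+2}$, and the difference has integral $A_{k+1}/2$. Thus
$2^k|N_k|\ls A_{k+1}$. Also $\Omega_{k+2}\setminus\Omega_k\subset N_k$ up to a
null set. Hence, outside $E_k:=\Omega_{k+1}\cup\Omega_{k+2}$ and
$\bigcup_{i>k}N_i$, almost every point avoids all $\Omega_i$ with $i>k$, and
there $T_{k+1}=Rf$. Using \eqref{3.5} on $\{|Rf|>2^k\}$ and on
$\bigcup_{i>k}N_i$, we find that
$$Y_k':=2^{-k}\int_{\T\setminus E_k}|T_{k+1}|^2\ls
D_k+Y_k^{1/2}\Big(D_k+\sum_{i>k}2^{k-i}A_{i+1}\Big)^{1/2}.$$
By \eqref{2.1}, it follows that $Y_k'$ is small.

Next, let $F_k:=\int_{\Omega_k}|T_k|$. If $V_k\ge\eta_0Y_k$, then $A_k=V_k$ and
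$F_k\le|\Omega_k|^{1/2}\|g_k\|_2\ls Y_k\le A_k/\eta_0$. Otherwise
$F_k\le\int|T_{k+1}|\rho$. Here $\rho=0$ on $\Omega_{k+2}\setminus N_k$. On
$\Omega_{k+1}$ we have $g\le-2^{k+1}$, and so $\rho\ls2^{-k}(g_--\mu^\nu_-)$.
The Cauchy-Schwarz inequality on $\T\setminus E_k$, $N_k$ and $\Omega_{k+1}$
then gives
$$F_k\ls Y_k^{1/2}(Y_k'+A_{k+1}+\eta_0Y_k)^{1/2}.$$
Thus $F_k$ is small. Finally, $T_{k+1}=T_{k+2}$ off $\Omega_{k+1}$, and
\eqref{3.5} yields
$$Y_k\ls Y_k'+Y_k^{1/3}(F_{k+1}+F_{k+2})^{2/3}.$$
So $Y_k$ is small, as required.
\end{proof}

The following construction of test functions is the heart of the proof.

\begin{proposition}\label{p2}
There exists $b=b(K)\in(0,1/10)$ such that the following holds for large $n$.
Let $w$ be admissible and let $\psi$ be a bounded Borel function on $\T$ with
\begin{equation}\label{3.6}
|\psi-S_t\psi|\le b\,w_t\quad\text{everywhere, for all } t>0.
\end{equation}
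Then there is a Borel function $\vz$ such that $|\vz|\le w$, $\vz=0$ on
$\{w=1\}$ and
\begin{equation}\label{3.7}
\Big|\int_s^\infty(S_t\vz+\psi-S_t\psi)(x)\,\frac{dt}{t^{3/2}}\Big|\ls
\frac{w_s(x)}{\sqrt s}\quad\text{for all } x\in\T,\ s>0 .
\end{equation}
If, in addition, $|\psi|\le w$, then for every $\ell>0$ there is a function
$\Psi_\ell$ with $|\Psi_\ell|\le\ell$, $|\vz-\Psi_\ell|\ls|w-\ell|$ and
\begin{equation}\label{3.8}
\|\Psi_\ell(x+B_t)-\Psi_\ell(x)\|_{(2)}\ls\ell\sqrt{t/\sigma}\quad
\text{if } t\le\sigma\text{ and } w_\sigma(x)\le(1+b)\ell .
\end{equation}
\end{proposition}

\begin{proof}
Let $\dz:=(1-\kappa)/100$, $h:=c\dz$ with a small absolute constant $c>0$, and
$b:=h^5$. The constants in $O(\cdot)$ below are absolute.

\emph{Step 1. Active scales.} For any $\vz$ with $|\vz|\le w$, and $s,\ell>0$,
define
\begin{align*}
Z_s&:=\bar\psi_s+\frac{\sqrt s}2\int_0^\infty
\frac{S_t(\vz-\psi)}{(t+s)^{3/2}}\,dt,\qquad
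\bar\psi_s:=\frac1s\int_0^sS_t\psi\,dt,\\
\beta_s(x,\ell)&:=s^{3/2}\int_0^\infty
\Big(\frac{w_t(x)}\ell-1-\frac ts\Big)_+\frac{dt}{(t+s)^{5/2}} .
\end{align*}
Equivalently,
\begin{equation}\label{3.9}
Z_s=\bar\psi_s-\psi+\frac{\sqrt s}2\int_0^\infty
\frac{S_t\vz+\psi-S_t\psi}{(t+s)^{3/2}}\,dt .
\end{equation}
Suppose that $\beta_s(x,\ell)\le2b$. Then $w_s(x)\le7\ell$, by Lemma \ref{l1}(i).
For $\dz s/2\le\tau\le s$, the kernel $(t+\tau)^{-3/2}-(t+s)^{-3/2}$ is
nonnegative and is $O(\dz^{-5/2}s(t+s)^{-5/2})$. Half of its integral against
$1+t/s$ equals $\tau^{-1/2}+s^{-1/2}-2\sqrt\tau/s$. Hence \eqref{3.6} and
\eqref{3.9} give
\begin{equation}\label{3.10}
\Big|\frac{Z_\tau(x)}{\sqrt\tau}-\frac{Z_s(x)}{\sqrt s}\Big|\le
\ell\Big[\frac1{\sqrt\tau}+\frac1{\sqrt s}-\frac{2\sqrt\tau}s
+\frac{O(\dz^{-5/2}b)}{\sqrt s}\Big].
\end{equation}

Let $\Gamma:=\{(1+h)^j:j\in\Z\}$. Call $s\in\Gamma$ \emph{active} for $(x,\ell)$
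if $w_{hs}(x)>(1+\dz h)\ell$ and $\beta_s(x,\ell)<2b$. This notion does not
involve $\vz$. If $\tau<s$ are both active, then $\tau\ge\dz s/2$. Indeed,
otherwise Lemma \ref{l1}(i) gives $w_t(x)/\ell-1-t/s\ge\dz h/4$ for
$t\in[h\tau,h\tau+h^2s]$, whence $\beta_s(x,\ell)\ge\dz h^3/8>2b$. In particular,
only finitely many scales are active. Moreover, for two active scales the right
side of \eqref{3.10} is less than $\ell(\tau^{-1/2}+s^{-1/2})$. Therefore
\begin{equation}\label{3.11}
\text{no two active scales $s,s'$ satisfy $Z_s(x)>\ell$ and $Z_{s'}(x)<-\ell$.}
\end{equation}

\emph{Step 2. Definition of $\vz$.} Let $\Theta(u):=\min\{1,u_+\}$ and
\begin{align*}
\alpha_s^\pm(x,\ell)&:=\Theta\Big(\frac{w_{hs}(x)-\ell}{\dz h\ell}-1\Big)\,
\Theta\Big(2-\frac{\beta_s(x,\ell)}b\Big)\,
\Theta\Big(\frac{\pm Z_s(x)-\ell}{\dz\ell}\Big),\\
\Psi_\ell(x)&:=\ell\Big[\sup_{s\in\Gamma}\alpha_s^-(x,\ell)
-\sup_{s\in\Gamma}\alpha_s^+(x,\ell)\Big].
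\end{align*}
Only active scales contribute, and each $Z_s(x)$ depends weak$^*$ continuously
on $\vz$. By dominated convergence, the map sending $\vz$ to
$x\mapsto\Psi_{w(x)}(x)$ is continuous on the convex, weak$^*$ compact and
metrizable set $\{\vz\in L^\infty(\T):|\vz|\le w\}$, which it maps into itself.
The Schauder-Tychonoff theorem provides a fixed point. We choose its
representative so that $\vz(x)=\Psi_{w(x)}(x)$ for all $x$. Since $w_{hs}\le1$,
we have $\vz=0$ on $\{w=1\}$.

\emph{Step 3. Proof of \eqref{3.7}.} Fix $y\in\T$. Put $X_\tau:=y+B_\tau$,
$v_\tau:=w_\tau(y)$ and
$$m(\tau):=\frac1{\log(1+h)}\int_\tau^{(1+h)\tau}v_t\,\frac{dt}t,\qquad
\gamma(\tau):=\frac{\tau m'(\tau)}{v_\tau}
=\frac{v_{(1+h)\tau}/v_\tau-1}{\log(1+h)} .$$
By Lemma \ref{l1}(i), $m(\tau)=(1+O(h))v_\tau$ and
$\gamma(\tau)\le\kappa+O(h)$.

Let $s$ be the point of $\Gamma$ in $[\tau,(1+h)\tau)$. Denote by
$\mathcal G_\tau$ the event that
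$$\Big|\frac{w_\sigma(X_\tau)}{v_{\tau+\sigma}}-1\Big|\le h^2\
\text{ for }\sigma\in\{0,hs,\tau\},\quad\text{and}\quad
\beta_s(X_\tau,w(X_\tau))\le b .$$
Its probability is $1-o(1)$. For the first conditions this is Lemma
\ref{l1}(ii). For the last, note that $\kappa(1+h)\le1$, so that
$v_{\tau+t}\le(1+o(1))(1+t/s)v_\tau$. Thus, on the event
$|w(X_\tau)/v_\tau-1|\le n^{-1/4}$, which has probability $1-o(1)$,
$$\Big(\frac{w_t(X_\tau)}{w(X_\tau)}-1-\frac ts\Big)_+\le
\frac{2|w_t(X_\tau)-v_{\tau+t}|}{v_\tau}+o(1)\Big(1+\frac ts\Big).$$
The right side has expectation $o(1)(1+t/s)$, and Markov's inequality applies.

By the Markov property, $\tau^{-1/2}(Z_\tau-\bar\psi_\tau)(X_\tau)$ and
$\tau\bar\psi_\tau(X_\tau)$ are the conditional expectations, given the path up
to time $\tau$, of
$$\frac12\int_\tau^\infty(\vz-\psi)(X_t)\,\frac{dt}{t^{3/2}}
\quad\text{and}\quad\int_\tau^{2\tau}\psi(X_t)\,dt .$$
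They are therefore continuous semimartingales, with drifts
$-\frac12\tau^{-3/2}(\vz-\psi)(X_\tau)$ and $(2S_\tau\psi-\psi)(X_\tau)$. Fix
$\tau_0>0$. For $\tau\in[\tau_0,2\tau_0]$, let
$$\vartheta(\tau):=1+19\dz+\dz\tau/\tau_0,\qquad
U_\tau:=Z_\tau(X_\tau)-\vartheta(\tau)m(\tau).$$
By \eqref{3.6}, the drift of $U_\tau$ is $I_\tau/\tau$, where
$$I_\tau=\tfrac12(Z_\tau-\vz)(X_\tau)+O(b)\,w_\tau(X_\tau)
-\tau\vartheta'm-\vartheta\gamma v_\tau .$$
We claim that $I_\tau\ge0$ on $\mathcal G_\tau\cap\{U_\tau>0\}$. Note that
$20\dz\le\vartheta-1\le21\dz$ and $\tau\vartheta'\le2\dz$. We distinguish two
cases.

\emph{Case 1)} $\gamma(\tau)\le3\dz$. Using only $\vz\le w$, we get
$$I_\tau/v_\tau\ge\tfrac12(\vartheta-1)-2\dz-3\dz\vartheta-O(h)>0 .$$

\emph{Case 2)} $\gamma(\tau)>3\dz$. Then
$w_{hs}(X_\tau)\ge(1+2\dz h)w(X_\tau)$. Also, by \eqref{3.10},
$$Z_s(X_\tau)\ge Z_\tau(X_\tau)-O(h)w(X_\tau)\ge(1+\dz)w(X_\tau).$$
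Hence $\alpha_s^+(X_\tau,w(X_\tau))=1$, and \eqref{3.11} forces
$\vz(X_\tau)=-w(X_\tau)$. Consequently,
$$I_\tau/v_\tau\ge\tfrac12(\vartheta+1)-2\dz-\kappa\vartheta-O(h)
\ge1-\kappa-13\dz-O(h)>0 .$$

This proves the claim. On the rest of $\{U_\tau>0\}$ we have
$Z_\tau(X_\tau)>0$, and so $-I_\tau\ls w(X_\tau)+w_\tau(X_\tau)+v_\tau$. By
Lemma \ref{l1}(ii) and H\"older's inequality,
$\|(I_\tau)_-\chi_{\{U_\tau>0\}}\|_{(3)}=o(1)v_\tau$. Tanaka's formula gives
$$(U_{\tau_0})_+\le\E\Big[(U_{2\tau_0})_++\int_{\tau_0}^{2\tau_0}
(I_\tau)_-\chi_{\{U_\tau>0\}}\,\frac{d\tau}\tau\,\Big|\,B_{\tau_0}\Big].$$
Let $e(\tau):=\|(Z_\tau(X_\tau)/m(\tau)-1-21\dz)_+\|_{(2)}$. From \eqref{2.4} we
deduce that $\|(U_{\tau_0})_+\|_{(3)}\ls(e(2\tau_0)+o(1))m(\tau_0)$. Since
$(u-\dz)_+^2\le u_+^3/\dz$, it follows that
\begin{equation}\label{3.12}
e(\tau_0)\ls\big(e(2\tau_0)+o(1)\big)^{3/2}.
\end{equation}
As $\tau\to\infty$, $Z_\tau$ tends uniformly to the mean of $\vz$ over $\T$, and
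$m(\tau)$ tends to the mean of $w$. Hence $e(\tau)=0$ for large $\tau$. By
\eqref{3.12}, there is $e_0=e_0(K)\in(0,1)$ such that, for large $n$,
$e(2\tau)\le e_0$ implies $e(\tau)\le e_0$. Thus $e\le e_0$ everywhere, and
$\E Z_\tau(X_\tau)\ls v_\tau$ for all $\tau>0$. The pair $(-\vz,-\psi)$
satisfies the same fixed point equation, so $|\E Z_\tau(X_\tau)|\ls v_\tau$.
Finally,
$$\E Z_\tau(X_\tau)=(S_\tau\bar\psi_\tau-\psi)(y)+\frac{\sqrt\tau}2
\int_\tau^\infty(S_t\vz+\psi-S_t\psi)(y)\,\frac{dt}{t^{3/2}},$$
and the first term is $O(v_\tau)$ by \eqref{3.6}. This proves \eqref{3.7}.

\emph{Step 4. Regularity of $\Psi_\ell$.} We have
$|\ell\partial_\ell\beta_s|\le\beta_s+2$. Hence each factor of $\alpha_s^\pm$ is
Lipschitz in $\log\ell$, uniformly in $s$ and $x$. So $\Psi_\ell(x)$ is
Lipschitz in $\ell$, and $|\vz-\Psi_\ell|\ls|w-\ell|$.

Assume now that $|\psi|\le w$. Then $Z_s$ is a sum of two terms
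$\int_0^\infty S_ug\,k(u)\,du$, where $|g|\le2w$ and $k(u)$ is
$\frac12\sqrt s(u+s)^{-3/2}$ or $s^{-1}\chi_{(0,s)}(u)$. Let $t\le s$. We bound
the standard deviation by \eqref{2.6} and the mean directly. As $\kappa<1$, this
gives
\begin{align*}
\|Z_s(x+B_t)-Z_s(x)\|_{(2)}&\ls\int_0^\infty\Big[\sqrt{t/u}\,w_{u+t}(x)k(u)\\
&\qquad\qquad+w_u(x)\,|k(u-t)\chi_{\{u>t\}}-k(u)|\Big]du
\ls\sqrt{t/s}\,w_s(x).
\end{align*}
By Lemma \ref{l1}(iii) and Minkowski's inequality, the same bound holds with
$w_{hs}$ or $\ell\beta_s(\cdot,\ell)$ in place of $Z_s$. Hence
\begin{equation}\label{3.13}
\|\alpha_s^\pm(x+B_t,\ell)-\alpha_s^\pm(x,\ell)\|_{(2)}^2\ls t/s
\end{equation}
if $w_s(x)\le14\ell$. If $w_s(x)>14\ell$, then $s$ is not active at $x$, and it
can be active at $x+B_t$ only if $w_s(x+B_t)\le w_s(x)/2$. So \eqref{3.13} holds
in this case too, by Lemma \ref{l1}(iii) and Chebyshev's inequality.

Let $t\le\sigma$ and $w_\sigma(x)\le(1+b)\ell$. If some $s\le\sigma/h$ is active
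for $(z,\ell)$, then $w_\sigma(z)\ge(1+\dz h/2)\ell$. This is false for $z=x$, and
it has probability $\ls t/\sigma$ for $z=x+B_t$. Summing \eqref{3.13} over the
remaining scales $s\in\Gamma$, we obtain \eqref{3.8}.
\end{proof}

We next show that $\vz-\psi$ almost annihilates the pieces removed in
Proposition \ref{p1}.

\begin{proposition}\label{p3}
Let $w,\psi,\vz$ be as in Proposition \ref{p2}, with $\{w=1\}\ne\emptyset$. Let
$\eta\in(0,b]$ and $\ell\in(0,1-2\eta]$, and let $n$ be large in terms of $K$ and
$\eta$. Suppose that $d\in W^{1,2}(\T)$ is continuous, $d\ge0$,
$|\Lambda d|\le\lz$ and $\Omega:=\{d>0\}\subset\{w\le\ell\}$. Put
$$s(x):=\inf\{s>0:\ w_s(x)\ge(1+\eta/2)\ell\}.$$

{\rm(i)} If $|\psi-S_t\psi|(x)\le N\ell\,t/s(x)$ for almost all $x\in\Omega$ and all
$t\le s(x)$, then
$$|\la\vz-\psi,\Lambda d\ra|\ls(1+N)\,\ell\lz|\Omega| .$$

{\rm(ii)} If $|\psi|\le\chi_{\{w=1\}}$, then
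$$|\la\vz-\psi,\Lambda d\ra|\ls\ell\lz\big[(\eta+o(1))|\Omega|
+|\{w<(1-\eta)\ell\}|\big].$$
\end{proposition}

By Lemma \ref{l1}(i), the mean of $w$ over $\T$ is $1-o(1)$. Also $w_s\to w$
almost everywhere as $s\to0$. Hence, for almost all $x\in\Omega$, we have
$0<s(x)<\infty$ and $w_{s(x)}(x)=(1+\eta/2)\ell$. The gain in (ii) comes from the
following inequality of Hardy type.

\begin{lemma}\label{l3}
In the setting of Proposition \ref{p3}, $\|\Lambda d\|_1\le2\lz|\Omega|$, and
$G:=\lz+[M(|\nabla d|^2)]^{1/2}$ satisfies
\begin{equation}\label{3.14}
\|d(x+B_t)-d(x)\|_{(2)}\ls\sqrt t\,G(x),\qquad\int_\Omega G^2\ls\lz^2|\Omega| .
\end{equation}
Moreover,
\begin{equation}\label{3.15}
\int_\Omega\frac{d(x)^2}{s(x)}\,dx=o(1)\,\lz^2|\Omega| .
\end{equation}
\end{lemma}

\begin{proof}
The function $\Lambda d$ has mean zero and is nonpositive off $\Omega$, which
gives the first assertion. By \eqref{2.2}, $\|\nabla d\|_q^q\ls\lz^q|\Omega|$ for
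$q=2,4$. Now \eqref{3.14} follows from \eqref{2.3}, \eqref{2.6} and the $L^2$
bound for $M$.

By Lemma \ref{l1}(i) and (ii), there is $\ez=o(1)$ such that
$S_t\chi_\Omega(x)\le\ez$ whenever $t\ge s(x)>0$. Let $j\in\Z$, $\sigma:=2^j$,
$E_j:=\{x\in\Omega:\sigma/2<s(x)\le\sigma\}$ and $\theta\in(0,1/2)$. If $g$
vanishes off $E_j$, then $|S_\sigma g|^2\le\ez S_\sigma(g^2)$ on $E_j$, and so
$\la g,S_\sigma g\ra\le\ez^{1/2}\|g\|_2^2$. H\"older's inequality on the Fourier
side gives $\|S_{\theta\sigma}g\|_2^2\le\ez^\theta\|g\|_2^2$. By duality,
$\chi_{E_j}S_{\theta\sigma}$ has norm at most $\ez^{\theta/2}$ on $L^2(\T)$.
On $E_j$, write
$$d=(d-S_{\theta\sigma}d)+S_{\theta\sigma}(d-S_\sigma d)+S_{(1+\theta)\sigma}d .$$
The first term is $O(\sqrt{\theta\sigma}\,\lz)$. The third is the mean of a random
variable which vanishes with probability at least $1-\ez$. Its square is thus at
most $2\ez$ times the variance, and so is $\ls\ez\sigma G^2$. Since
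$\sum_j2^{-j}\|d-S_{2^j}d\|_2^2\ls\|\nabla d\|_2^2$ by Plancherel's theorem,
summation over $j$ bounds the left side of \eqref{3.15} by
$C(\theta+\ez^\theta+\ez)\lz^2|\Omega|$. It remains to take
$\theta:=|\log\ez|^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
Let $\Psi:=0$ in case (i) and $\Psi:=\Psi_\ell$ in case (ii). Let
$O:=\{w>(1+\eta)\ell\}$, and write $\vz=\Psi+\vz_1+\vz_2$ with
$\vz_2:=(\vz-\Psi)\chi_O$.

Fix $x\in\Omega$ with $s:=s(x)\in(0,\infty)$. For $z\in O$, Lemma \ref{l1}(i) gives
$w_s(z)-w_s(x)\gs\eta w(z)$. Hence $w\chi_O\ls\eta^{-2}\ell^{-1}(w_s-w_s(x))^2$ and,
by Lemma \ref{l1}(iii),
$$S_t(w\chi_O)(x)\ls\eta^{-2}\ell\,t/s\quad\text{for } t\le s .$$
This bounds $S_t\vz_2(x)$. It also shows that in case (ii) the hypothesis of (i)
holds with $N\ls\eta^{-2}$. For $t>s$ we use \eqref{3.7} and
$|\vz-\vz_2|\ls\ell$. Since $\vz_2(x)=0$, we find that, uniformly in $\ez\le s$,
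$$\Big|\int_\ez^\infty(I-S_t)(\vz_2-\psi)(x)\,\frac{dt}{t^{3/2}}\Big|\ls
\frac{(\eta^{-2}+N)\,\ell}{\sqrt{s(x)}} .$$
For $\ez>s$ the left side is $O(\|\vz_2-\psi\|_\infty/\sqrt{s(x)})$, so dominated
convergence applies in \eqref{2.3}. With \eqref{3.15}, we get
$$|\la\vz_2-\psi,\Lambda d\ra|\le o(1)(1+N)\,\ell\lz|\Omega| .$$
As $|\vz_1|\ls\ell$, this proves (i).

In case (ii), $|\vz_1|\ls\eta\ell+\ell\chi_{\{w<(1-\eta)\ell\}}$, so
$\la\vz_1,\Lambda d\ra$ obeys the required bound. It remains to treat $\Psi$. By
symmetry,
$$\la\Psi,d-S_td\ra=\int_\Omega\E\big[(\Psi(x)-\Psi(x+B_t))\,
(d(x)-d(x+B_t))_+\big]\,dx .$$
By \eqref{3.8} and $|\Psi|\le\ell$, the first factor has norm
$\ls\ell(t/s(x))^{1/4}$ for all $t>0$. Hence, by \eqref{2.3} and Lemma \ref{l3},
\begin{align*}
|\la\Psi,\Lambda d\ra|&\ls\ell\int_\Omega\int_0^\infty
\Big(\frac t{s(x)}\Big)^{1/4}\min\{d(x),\sqrt t\,G(x)\}\,\frac{dt}{t^{3/2}}\,dx\\
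&\ls\ell\int_\Omega\Big(\frac{G(x)\,d(x)}{\sqrt{s(x)}}\Big)^{1/2}dx
=o(1)\,\ell\lz|\Omega| .\qedhere
\end{align*}
\end{proof}

We can now prove the periodic form of the main inequality.

\begin{proposition}\label{p4}
If $n$ is large in terms of $K$, then, for all $f\in C^\infty(\T)$ with $\int f=0$,
$$\int\Phi(M_\zeta^Lf)\ls_n\int\Phi(|f|+|Rf|),\quad\text{where }\
M_\zeta^Lf:=\sup_{0<r<L/4}|\zeta_r*f| .$$
\end{proposition}

\begin{proof}
We keep the notation of Proposition \ref{p1}. Let
$H_0:=|f|+\sup_k2^k\chi_{\Omega_k}$. This function is bounded, and
$\int\Phi(H_0)\ls\cD+\cY$. Following Rubio de Francia \cite{Ru}, define
$H\ge H_0$ by
$$H^\kappa:=\sum_{j\ge0}(2C_0)^{-j}M^j(H_0^\kappa).$$
Then $S_t(H^\kappa)\le2C_0H^\kappa$. The sublinear map
$H_0^\kappa\mapsto H^\kappa$ has norm at most $2$ on $L^{1/\sqrt\kappa}$ and on
$L^\infty$. Therefore
$|\{H>t\}|\ls\int_{\{H_0>t/16\}}(H_0/t)^{\sqrt\kappa}$. We may assume that
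$p\ge(1+\sqrt\kappa)/2$, and then
\begin{equation}\label{3.16}
\sum_k\omega_kQ_k\ls\cD+\cY,\quad\text{where }\ Q_k:=2^k|\{H>2^k\}| .
\end{equation}
Since $2\kappa^2=K'$, the weight $w^{(k)}:=\min\{1,2^k/H\}^{K'/n}$ is admissible
for every $k\in\Z$. For $i\ge k$, let $\ell_{i,k}:=2^{-(i-k)K'/n}$. Then
$\Omega_i\subset\{w^{(k)}\le\ell_{i,k}\}$ and, by \eqref{2.1} and $K'>K$,
\begin{equation}\label{3.17}
\omega_{k-1}-\omega_k\ls\frac{\omega_k}n,\qquad
\sum_{k\le i}\omega_k\,\ell_{i,k}\ls n\,\omega_i .
\end{equation}

\emph{Step 1. Proof that $\cY\ls\cD$.} Let $\eta\in(0,b]$,
$J:=\lceil8\eta n\rceil$ and $j:=\lfloor\eta n/2\rfloor$. Fix $k$. Since
$g_k=g_{k-J}+\sum_{k-J\le i<k}a_i$, \eqref{3.1} gives
\begin{equation}\label{3.18}
\int_{\{H>2^k\}}|g_k|\ls2^{-J}Q_k+\sum_{k-J\le i<k}Y_i .
\end{equation}
If $\{H\le2^k\}\ne\emptyset$, apply Proposition \ref{p2} with $w:=w^{(k)}$ and
$\psi:=\frac b4(\operatorname{sgn}g_k)\chi_{\{w=1\}}$. Condition \eqref{3.6} holds
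by Lemma \ref{l1}(i). We have
\begin{equation}\label{3.19}
\la\psi-\vz,f-g_k\ra=\sum_{i\ge k}\la\psi-\vz,a_i\ra .
\end{equation}
Here $\la\psi,g_k\ra=\frac b4\int_{\{H\le2^k\}}|g_k|$, while $|\la\vz,g_k\ra|$ is
bounded by \eqref{3.18}. The terms with $i<k+J$ are $O(Y_i)$. For $i\ge k+J$ we
have $\ell_{i,k}\le1-2\eta$ and
$\{w<(1-\eta)\ell_{i,k}\}\subset\{H>2^{i+j}\}$, and we use Proposition
\ref{p3}(ii) with $d=d_i$ and $\lz=2^{i+4}$. Altogether,
\begin{align*}
\|g_k\|_1\ls{}&\int w^{(k)}|f|+2^{-J}Q_k+\sum_{|i-k|\le J}Y_i\\
&+\sum_{i\ge k}\ell_{i,k}\big[(\eta+o(1))Y_i+2^{-j}Q_{i+j}\big].
\end{align*}
If $\{H\le2^k\}=\emptyset$, this follows from \eqref{3.18} alone.

Multiply by $\omega_{k-1}-\omega_k$ and sum over $k$. At a point where
$2^i\le|f|<2^{i+1}$, we have
$\sum_k(\omega_{k-1}-\omega_k)w^{(k)}\ls\omega_i$, by \eqref{3.17} for $k\le i$ and
by telescoping for $k>i$. So the first term contributes $\ls\cD$. For the other
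terms we use \eqref{3.16}, \eqref{3.17} and the fact that $\omega_i\sim\omega_k$
when $|i-k|\le n$. The result is
$$\cN\ls\cD+(\eta+o(1))(\cD+\cY).$$
Choose $\eta$ small in terms of $K$, and then $n$ large. Since $\cY<\infty$,
Proposition \ref{p1} gives $\cY\ls\cD$.

\emph{Step 2. The maximal function.} From now on $n$ is fixed. Let $k\in\Z$,
$w:=w^{(k)}$ and $E:=\{M_\zeta^Lf>2^{k+3}\}\cap\{w=1\}$, and assume that $|E|>0$.
By Vitali's lemma, there are finitely many disjoint balls $B(x_m,r_m)$ in $\T$
with
$$x_m\in E,\qquad|\zeta_{r_m}*f(x_m)|>2^{k+3},\qquad|E|\ls_n\sum_mr_m^n .$$
Let $\psi_0:=\sum_m\pm\zeta((x_m-\cdot)/r_m)$, with the signs of
$\zeta_{r_m}*f(x_m)$. Since $|g_k|\le2^{k+2}$, we have
$2^k|E|\ls_n\la\psi_0,f-g_k\ra$.

Let $x\in\T$ and $\varrho:=\operatorname{dist}(x,\{w=1\})$. We claim that
\begin{equation}\label{3.20}
|\psi_0-S_t\psi_0|(x)\ls_n\min\{1,t/\varrho^2\}\ls_nw_t(x).
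\end{equation}
A ball $B(x_m,r_m)$ which meets $B(x,\varrho/2)$ has $r_m\ge\varrho/2$. So the
first inequality follows from Taylor's formula and the boundedness of $\psi_0$.
If $t>\varrho^2$, choose $x_0$ with $w(x_0)=1$ and $|x-x_0|^2\le t$. Comparing
Gaussian kernels, we get $w_t(x)\gs_nw_{t/2}(x_0)\gs1$. For smaller $t$, the second
inequality then follows from Lemma \ref{l1}(i).

By \eqref{3.20}, $\psi:=c_n\psi_0$ satisfies \eqref{3.6} for some $c_n>0$. Let
$\vz$ be given by Proposition \ref{p2}. We claim that
$$|\la\psi-\vz,a_i\ra|\ls_n\ell_{i,k}Y_i\quad\text{for all } i\ge k .$$
If $\ell:=\ell_{i,k}$ is small in terms of $n$ and $K$, then \eqref{3.20} with
$t=s(x)$ gives $s(x)/\varrho^2\ls_n\ell$. Hence Proposition \ref{p3}(i) applies with
$\eta=b$ and $N\ls_n1$. Otherwise the claim follows from $\|a_i\|_1\ls Y_i$. By
\eqref{3.19}, we conclude that
$$2^k|\{M_\zeta^Lf>2^{k+3}\}|\ls_nQ_k+\int_{\{H>2^k\}}w^{(k)}|f|
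+\sum_{i\ge k}\ell_{i,k}Y_i ,$$
which is also true if $|E|=0$. Multiply by $\omega_k$ and sum over $k$. By
\eqref{3.17} and $H\ge|f|$,
$$|f|\sum_{k:\,2^k<H}\omega_kw^{(k)}\ls_n|f|\,\frac{\Phi(H)}H\le\Phi(|f|).$$
With \eqref{3.16}, \eqref{3.17} and Step 1, this gives
$\int\Phi(M_\zeta^Lf)\ls_n\cD+\cY\ls\cD$.
\end{proof}

For the counterexample we use the correction scheme of \cite{Wo,BW} and the
building block of \cite{AK}. In this proposition, constants may depend on $n$ and
$p$.

\begin{proposition}\label{p5}
If $n\ge2$ and $0<p<(n-1)/(n+1)$, then \eqref{1.1} fails.
\end{proposition}

\begin{proof}
Assume \eqref{1.1}, and take $L=1$. Let $f$ be a trigonometric polynomial of mean
zero, and let $\phi\ne0$ be a Schwartz function with compactly supported Fourier
transform. For $f_N:=\phi(\cdot/N)f$ and $N\to\infty$, we have
$$Rf_N(x)=\phi(x/N)Rf(x)+O\big(N^{-1}(1+|x|/N)^{-(n+1)/p}\big).$$
Convolution with a fixed Schwartz function isolates the frequency $e_1$, so the
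grand maximal function of $f_N$ is at least $c|\hat f(e_1)\phi(x/N)|$. Applying
\eqref{1.1} to $f_N$ and passing to the limit, we get
$|\hat f(e_1)|\le C(\|f\|_p+\|Rf\|_p)$. This extends to all smooth $f$ of mean zero.

Let $k(x):=c_n|x|^{-n-1}$, where $c_n$ is the constant in the Poisson kernel, and
let $k^\#$ be its periodization. Let $u$ be a finite linear combination of Dirac
masses on $\T$, and take $f=\Lambda e^{-\ez\Lambda}u$. As $\ez\to0$, we have
$f\to-k^\#*u$ and $Rf\to0$ in $L^p$, by dominated convergence, since $p(n+1)<n$.
Thus
\begin{equation}\label{3.21}
|\hat u(e_1)|\le C\|k^\#*u\|_p .
\end{equation}

Let $\alpha:=n/(n+1)$. On the unit cube centered at $0$, $k^\#-k$ is bounded. By
scaling and dominated convergence, $\theta^{-\alpha}\int(|1-\theta k^\#|^p-1)$
tends to $\int_\rn(|1-k|^p-1)$ as $\theta\to0^+$. This limit is a positive
multiple of
\begin{align*}
\int_0^\infty\frac{|1-v|^p-1}{v^{1+\alpha}}\,dv
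&=\mathrm B(-\alpha,p+1)+\mathrm B(\alpha-p,p+1)\\
&=\frac{\pi\,\Gamma(p+1)}{\Gamma(1+\alpha)\Gamma(1+p-\alpha)}
\Big[\frac1{\sin\pi(\alpha-p)}-\frac1{\sin\pi\alpha}\Big],
\end{align*}
where the beta function is continued analytically. The last expression is
negative, because $1-\alpha<\alpha-p<\alpha$. So we can fix $\theta>0$ with
$q:=\int|1-\theta k^\#|^p<1$.

Given $u$ as above, $\nu\in C^\infty(\T)$ and an integer $N$, put
$$u':=u-\theta N^{-n-1}\sum_{z\in N^{-1}\Z^n/\Z^n}\nu(z)\,\dz_z .$$
Then $u'-u$ has total variation $O(1/N)$, and
$$k^\#*(u-u')(x)=\theta\nu(x)k^\#(Nx)+O\big(N^{-1}(k^\#(Nx)+\log N)\big).$$
Therefore
$\limsup_{N\to\infty}\|k^\#*u'\|_p^p\le\|k^\#*u-\nu\|_p^p+q\|\nu\|_p^p$. Taking $\nu$
close to $k^\#*u$ in $L^p$, we can multiply $\|k^\#*u\|_p^p$ by a factor at most
$(1+q)/2$, while changing $\hat u(e_1)$ as little as we wish. Iterating from
$u=\dz_0$, we contradict \eqref{3.21}.
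\end{proof}

It remains to pass from the torus to $\rn$.

\begin{proof}[Proof of Theorem \ref{t1}]
Let $f\in L^2(\rn)$. The bound
$\|f\|_{L^\Phi}+\|Rf\|_{L^\Phi}\le C\|f\|_{H_\Phi}$ follows from $|g|\le M_\zeta g$
and the boundedness of the Riesz transforms on $H_\Phi(\rn)$.

Conversely, let $f,|Rf|\in L^\Phi(\rn)$. Since $t\le\Phi(t)/\Phi(1)+t^2$, both
functions are integrable, and so $\int_\rn f=0$. Let $f^L$ be the $L$-periodization
of $f$. Comparing Fourier coefficients, we see that $Rf^L$ is the periodization of
$Rf$. Apply Proposition \ref{p4} to $S_\ez f^L$ and let $\ez\to0$. By convergence in
$L^1(\T)$, Fatou's lemma and the subadditivity of $\Phi$,
$$\int_{[-L/2,L/2]^n}\Phi(M_\zeta^Lf^L)\ls_n\int_\rn\Phi(|f|+|Rf|).$$
For fixed $r$ and $x$, $\zeta_r*f^L(x)\to\zeta_r*f(x)$ as $L\to\infty$. Another use
of Fatou's lemma gives
$$\int_\rn\Phi(M_\zeta f)\ls_n\int_\rn\Phi(|f|+|Rf|).$$
Applying this to $f/\lz$ for all $\lz>0$, we obtain (i). Part (ii) is Proposition
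\ref{p5}. Together they show that $1-\frac2{n+1}\le p_n\le1-\frac Kn$ for every
$K\in(1,2)$ and all $n\ge n_0(K)$. Hence $n(1-p_n)\to2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
The sub-mean value inequality for $|F|^p$ (see \cite[Section 9]{FS}) gives
$\|F(\cdot,t)\|_{L^\infty}\le Ct^{-n/p}$. Hence, for $\ez>0$, the functions
$F(\cdot,t+\ez)$ are bounded in $L^2(\rn)$. They are therefore the Poisson integrals
of $F(\cdot,\ez)=(-Rf,f)$, where $f$ is the vertical component of $F(\cdot,\ez)$. By
Theorem \ref{t1}(i) and the Poisson maximal characterization of $H^p(\rn)$ \cite{FS},
$$\|F(\cdot,\cdot+\ez)^*\|_{L^p}\le C\|F(\cdot,\ez)\|_{L^p}.$$
Fatou's lemma gives $F^*\in L^p(\rn)$. So $F$ has nontangential limits almost
everywhere, by Calder\'on's theorem, and the right side tends to
$C\|F(\cdot,0)\|_{L^p}$ by dominated convergence.
\end{proof}

\end{document}
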